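\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=$(\alph*)$,leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\V}{{\bf V}}
\newcommand{\LI}{{\bf LI}}
\newcommand{\malcev}{\mathbin{\text{\textcircled{\scriptsize m}}}}
\newcommand{\Lin}{{\sf Lin}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\op}{{\rm op}}

\title{Monoid quantifiers and circuits with linearly many wires}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Sentences on words with monoid quantifiers and arbitrary numerical
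  predicates describe bounded-depth circuits whose gates multiply in a
  finite monoid. Which regular languages such circuits recognize is a
  long-standing question that includes the comparison of ${\rm ACC}^0$
  with ${\rm NC}^1$. We consider circuits with linearly many wires and
  determine the languages with a neutral letter that they recognize,
  for every pseudovariety of gates added to the Boolean ones. All these
  languages are regular, and they form the closure of the languages of
  the gates under unambiguous products. Thus, for linearly many wires,
  the Crane Beach conjecture holds for all monoid quantifiers, and
  solvable gates give exactly the regular languages predicted by
  Straubing's conjecture, for every modulus. It also follows that
  majority needs a superlinear number of wires in ${\rm ACC}^0$, even
  when gates for arbitrary regular languages are added.
\end{abstract}

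\section{Introduction}

A finite monoid can serve as a recognizer of regular languages, as a
quantifier, or as a gate. By the work of Barrington and
Th\'erien~\cite{Bar89,BT88}, bounded-depth circuits of polynomial size
with aperiodic, solvable, and arbitrary monoid gates give
${\rm AC}^0$, ${\rm ACC}^0$, and ${\rm NC}^1$, respectively.
Straubing's conjecture~\cite{BCST92,Str94} asserts that a regular
language lies in ${\rm ACC}^0[m]$ only if every group in its stable
monoid is solvable, of order dividing a power of~$m$. This is known for
$m=1$ and for prime powers~\cite{BCST92,Smo87}. For other moduli,
strong lower bounds for such languages still require restrictions such
as symmetry or very small depth. We refer to~\cite{KS26,Pag26,Tom26}
for the current situation.

Borlido and Gehrke~\cite{BG21} approach these questions through Stone
duality. They describe the effect of a layer of quantifiers by a
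semidirect product of Boolean spaces with internal monoids. The
recognizers obtained by iterating this construction are infinite, and
to separate classes one has to know which syntactic monoids they can
produce. The simplest possible answer is that, in the presence of a
neutral letter, they produce only finite ones. This is known as the
\emph{Crane Beach property}. It holds when the numerical predicates are
order and addition~\cite{KS12,RS07}, but fails for first-order logic
with arbitrary predicates~\cite{BILST05}.

In this paper we answer both questions for circuits with linearly many
wires. The wiring is arbitrary, the depth is any constant, and the
gates come from any pseudovariety~$\V$ that provides the Boolean gates
and is closed under reversal. Our main result, Theorem~\ref{t:main},
states that \emph{a language with a neutral letter has such circuits if
and only if it is regular and its syntactic monoid belongs to
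$\LI\malcev\V$}. This Mal'cev product is the algebraic counterpart of
closure under unambiguous products. It creates no new groups, and it
equals~$\V$ for the aperiodic monoids, the solvable monoids, and the
pseudovarieties in Straubing's conjecture. We do not settle that
conjecture for polynomial size. Our lower bounds are superlinear, and
we claim no explicit rate.

The closest earlier result is due to Kouck\'y, Pudl\'ak and
Th\'erien~\cite{KPT05}, who found the \emph{regular} languages with a
neutral letter that have linearly many wires in ${\rm AC}^0$ and in
${\rm ACC}^0$ (see also~\cite{CP22}). They use communication
complexity. That measure does not detect majority or counting modulo a
new prime, which need little communication, and it does not distinguish
solvable from non-solvable gates, since any non-abelian group already
needs linear communication. Chattopadhyay, Goyal, Pudl\'ak and
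Th\'erien~\cite{CGPT06} proved superlinear bounds for circuits made of
modular gates alone. For non-commutative monoids, Barrington and
Straubing~\cite{BS95} proved superlinear bounds for programs, which are
the circuits with a single gate, in the tradition of the theorem of
Hodes and Specker~\cite{HS68}. We know of no earlier superlinear bound
on wires for majority in ${\rm ACC}^0$, or for a non-solvable group in
circuits with solvable gates.

The proof has two independent halves, linked by a notion of
sensitivity. After the background of Section~\ref{s:prelim}, we
consider in Section~\ref{s:sens} the edits of a word that replace a
short factor by another one with the same image in a given finite
monoid. We show that if only a sublinear number of disjoint edits can
affect membership, then the language is regular and lies in the
expected Mal'cev product. Section~\ref{s:dec} contains three
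decomposition lemmas. They are combined in Section~\ref{s:repl} to show
that linearly many wires force sublinear sensitivity. The idea is that
the effect of an edit on the gates can be cancelled by moving neutral
letters elsewhere in the word. Section~\ref{s:main} contains the main
theorem and its logical reading, and Section~\ref{s:ex} treats
existential, modular, and majority quantifiers in turn.

\section{Preliminaries}\label{s:prelim}

We fix notation and state the known results that will be used. General
background may be found in~\cite{Str94}. All alphabets are finite.

\subsection{Monoids and languages}

We write $U_1$ for the monoid $\{0,1\}$ under multiplication, and
$M^\op$ for the reverse of a monoid~$M$. Throughout, $\V$ is a
pseudovariety of finite monoids that \emph{contains $U_1$ and is closed
under reversal}.

A letter is \emph{neutral} for a language if inserting or deleting it
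never affects membership. Given $L\subseteq A^*$ and a new letter
$\Box$, called \emph{blank}, we say that a word over $A\cup\{\Box\}$
\emph{spells} the word obtained by erasing its blanks. We let $L^\Box$
be the set of words that spell a word of~$L$.

If $\alpha$ is the syntactic morphism of a regular language, there is
$s\geq1$ with $\alpha(A^s)=\alpha(A^{2s})$. The \emph{stable monoid} of
the language is $\alpha(A^s)\cup\{1\}$.

\subsection{Unambiguous products}

A finite semigroup is \emph{locally trivial} if $fsf=f$ for all its
elements $s$ and idempotents~$f$. The pseudovariety $\LI\malcev\V$
consists of the finite monoids that admit a relational morphism to a
monoid of~$\V$ under which the preimage of each idempotent is locally
trivial. Every group in $\LI\malcev\V$ belongs to~$\V$. Hence
$\LI\malcev\V=\V$ whenever $\V=\overline{\bf H}$, the class of finite
monoids whose subgroups lie in a given pseudovariety of groups~$\bf H$.

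A product $KaK'$, where $a$ is a letter, is \emph{left deterministic}
if $K\cap KaA^*=\emptyset$, and \emph{right deterministic} if
$K'\cap A^*aK'=\emptyset$.

\begin{theorem}[\cite{PST88,PZ23}]\label{t:upol}
  The languages over $A$ recognized by monoids of $\LI\malcev\V$ form
  the unambiguous polynomial closure of those recognized by monoids
  of~$\V$. This is the least class that contains the latter and is
  closed under disjoint unions and under left and right deterministic
  products.
\end{theorem}

\subsection{Circuits and programs}

Let $M$ be a finite monoid. An \emph{$M$-circuit} on words of length
$n$ is an acyclic graph whose nodes are the $n$ \emph{positions} and
some \emph{gates}, and whose edges are called \emph{wires}. Parallel
wires are allowed. A position carries its letter and a gate carries an
element of~$M$. The wires entering a gate are linearly ordered, and each
is labelled by a function from the possible values of its source
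to~$M$. The value of the gate is the ordered product of the elements so
obtained. A word is accepted if the value of a designated output gate
lies in a designated subset of~$M$.

We let $\Lin(\V)$ be the class of languages recognized, for some
$M\in\V$, by a family of $M$-circuits of bounded depth with $O(n)$
wires. No uniformity is assumed. The monoid $U_1$ provides negation and
conjunctions and disjunctions of any fan-in. Closure under reversal
costs nothing, since the order of the wires may be reversed. Up to
constant factors in depth and wires, $(U_1\times\Z_m)$-circuits are the
usual ${\rm ACC}^0[m]$ circuits. The class $\Lin(\V)$ is closed under
Boolean operations and under quotients by words. If $L$ has a neutral
letter, then $L\in\Lin(\V)$ exactly when $L^\Box\in\Lin(\V)$.

A \emph{program} over $M$ is a sequence of \emph{instructions}. Each
instruction is either a constant of $M$, or \emph{reads} one position
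and applies to its letter a function with values in~$M$. The value of
the program is the ordered product of the results.

\subsection{Combinatorial tools}

We use Ramsey's theorem, the Erd\H os--Szekeres theorem and the
sunflower lemma without quantitative bounds. We also need the next two
results.

\begin{theorem}[Simon~\cite{Sim90}]\label{t:simon}
  Let $M$ be a finite monoid. The letters of any non-empty word over
  $M$ are the leaves of an ordered tree, of height bounded in terms
  of~$|M|$, in which each inner node either has two children or has
  children that all have the same idempotent value. Here the value of a
  node is the product of the leaves below it.
\end{theorem}

\begin{theorem}[van Emde Boas and Kruyswijk, see
  {\cite[Theorem~1.1]{AGP94}}]\label{t:zero}
  A sequence of elements of $\Z_m^t$ with no non-empty subsequence of
  sum zero has length at most $m(1+t\ln m)$.
\end{theorem}

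In asymptotic statements, $n$ ranges over an infinite set of integers,
and constants do not depend on~$n$. \emph{Passing to a subsequence}
means replacing this set by an infinite subset.

\begin{lemma}\label{l:gap}
  Let $\mu_n$ be measures on $\N$ of total mass $O(n)$, and let
  $\delta>0$. After passing to a subsequence, there are a constant
  $T\geq1$ and integers $T_n\to\infty$ with
  $\mu_n((T,T_n])\leq\delta n$. One may take $T_n$ to grow as slowly as
  desired.
\end{lemma}
\begin{proof}
  Pass to a subsequence on which $f(t)=\lim_n\mu_n([0,t])/n$ exists for
  every~$t$. The function $f$ is bounded and non-decreasing, so
  $\sup f-f(T)<\delta$ for some~$T\geq 1$. For each fixed $t$ we then
  have $\mu_n((T,t])\leq\delta n$ for all large~$n$. Any sufficiently
  slow sequence $T_n\to\infty$ will do.
\end{proof}

\section{Languages of sublinear sensitivity}\label{s:sens}

This section does not involve circuits. We fix a language
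$L\subseteq A^*$ and a morphism $\eta\colon A^*\to N$ onto a finite
monoid that sends only the empty word to~$1$.

\begin{definition}
  An \emph{$r$-edit} of a word replaces an occurrence of a non-empty
  factor $g$ by a word $h$ with $\eta(g)=\eta(h)$ and $|g|,|h|\leq r$.
  It is \emph{critical} if it changes membership in~$L$. Edits of the
  same word are \emph{disjoint} if the occurrences they replace do not
  overlap. We let $\sigma_r(n)$ be the largest number of disjoint
  critical $r$-edits of a word of length at most~$n$. We call $L$
  \emph{$\eta$-insensitive} if $\sigma_r(n)=o(n)$ for every~$r$.
\end{definition}

Insensitivity says that most edits are harmless. The next proposition
shows that \emph{every} edit is harmless, provided it is surrounded by
enough repetitions of an idempotent.

\begin{proposition}\label{p:middle}
  If $L$ is $\eta$-insensitive, there is $k\geq1$ such that
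  \[
    x\,\alpha_1\cdots\alpha_k\,s\,\beta_1\cdots\beta_k\,y\in L\iff
    x\,\alpha_1\cdots\alpha_k\,s'\,\beta_1\cdots\beta_k\,y\in L
  \]
  for all $x,y\in A^*$, whenever $\eta$ sends $s$, $s'$ and all the
  words $\alpha_i$, $\beta_i$ to the same idempotent.
\end{proposition}
\begin{proof}
  Suppose not. A counterexample for $k+1$ is one for $k$, so a single
  idempotent $e$ gives counterexamples for all~$k$. We have $e\neq1$,
  so the words in $\eta^{-1}(e)$ are non-empty. Fix one of
  them,~$\gamma$.

  Every word of length $|N|$ has the same image as a shorter word. So
  two words with the same image are joined by a chain of $|N|$-edits.
  For each $k$ we therefore have a \emph{witness}, by which we mean
  words
  \[
    w=x\,\alpha_1\cdots\alpha_k\,ugv\,\beta_1\cdots\beta_k\,y,\qquad
    w'=x\,\alpha_1\cdots\alpha_k\,uhv\,\beta_1\cdots\beta_k\,y,
  \]
  exactly one of which is in $L$, where $g\to h$ is an $|N|$-edit and
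  the words $\alpha_i$, $\beta_i$, $ugv$ have image~$e$.

  We will change $w$ and $w'$ by \emph{common} edits, made at the same
  place in their common prefix or suffix. For all $r$ and $D$ there is
  $j_0(r,D)$ such that $j>2\sigma_r(Dj)$ whenever $j\geq j_0(r,D)$.
  This gives the following principle.
  \begin{itemize}
  \item[$(*)$] If two words of length at most $Dj$ have at least
    $j\geq j_0(r,D)$ disjoint common $r$-edits, then one of these edits
    is critical for neither word.
  \end{itemize}
  Put $C=14|N|$, $r=2C+2|\gamma|$ and $D=4C+7|\gamma|$. Fix a positive
  multiple $k$ of $4$ with $k/4\geq j_0(r,D)$.

  \emph{Shortening.} Take a witness for which $\ell=\max(|w|,|w'|)$ is
  least. The $2k+4$ words $x,y,u,v,\alpha_i,\beta_i$ contain at least
  $\ell/|N|-(2k+5)$ disjoint factors of length~$|N|$, and each of them
  can be shortened by an edit. If $\ell\geq2|N|(2k+5)$, there are at
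  least $\ell/(2|N|)$ such factors, and $(*)$ gives a shorter witness.
  Hence $\ell\leq Ck$.

  \emph{Planting copies of $\gamma$.} At least $k/2$ of the $\alpha_i$
  have length at most $2C$, and replacing one of these by $\gamma$ is
  an $r$-edit. The same holds for the~$\beta_i$. Using $(*)$ with
  $j=k/4$, we make such replacements one at a time, keeping a witness,
  until $k/4$ have been made on each side. The lengths remain at most
  $(C+|\gamma|)k$. Call the new copies of $\gamma$ \emph{marked}.

  \emph{Growing.} Suppose there are $j\geq k/4$ marked copies on each
  side. By $(*)$, we can replace some marked copy on the left by two
  marked copies, and then do the same on the right, without changing
  the membership of either word. Indeed, the words to which $(*)$ is
  applied have length at most
  $(C+|\gamma|)k+(2j+1)|\gamma|\leq Dj$. We continue until $j=kp_0$,
  where $p_0\geq j_0(r,Dk+4|\gamma|)$ is a positive integer. On each
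  side the marked copies form at most $k$ runs, so some run contains
  $p_0$ consecutive copies. Thus the two words are now $W(p_0,p_0)$ and
  $W'(p_0,p_0)$, where
  \[
    W(p,q)=x'\gamma^p\,Y\,\gamma^qy',\qquad
    W'(p,q)=x'\gamma^p\,Y'\,\gamma^qy',\qquad \eta(Y)=\eta(Y')=e.
  \]
  The words $x',y',Y,Y'$ are fixed from now on.

  \emph{Sliding.} Consider the pairs $(p,q)$ with $p,q\geq p_0$,
  $p\leq3q$ and $q\leq3p$. For these, $W(p,q)$ and $W'(p,q)$ have
  length at most $(Dk+4|\gamma|)\min(p,q)$. Duplicating any one of the
  $p$ copies on the left has the same result, and likewise on the
  right. By $(*)$, increasing $p$ or $q$ by one therefore changes the
  membership of neither word. Every pair under consideration can be
  reached in this way from $(p_0,p_0)$. So exactly one of $W(p,q)$ and
  $W'(p,q)$ lies in $L$, for each such pair.

  Finally, let $t$ be large and consider $x'\gamma^{t+1}y'$. For every
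  $p$ between $t/4$ and $3t/4$, replacing the $(p+1)$-st copy of
  $\gamma$ by $Y$ or by $Y'$ gives $W(p,t-p)$ or $W'(p,t-p)$. One of
  these two edits is critical. We have found $\Omega(t)$ disjoint
  critical edits of bounded size in a word of length $O(t)$, a
  contradiction.
\end{proof}

\begin{theorem}\label{t:sens}
  If $L$ is $\eta$-insensitive, then $L$ is regular. If moreover
  $N\in\V$, then the syntactic monoid of $L$ belongs to $\LI\malcev\V$.
\end{theorem}
\begin{proof}
  Let $\alpha$ be the syntactic morphism and let $k$ be given by
  Proposition~\ref{p:middle}. By Ramsey's theorem, every sufficiently
  long word has $2k+2$ consecutive non-empty factors with the same
  idempotent image under~$\eta$. Deleting the $(k+1)$-st does not
  change the image under~$\alpha$. So each syntactic class contains a
  word of bounded length, and $L$ is regular.

  Under the relational morphism $\eta\circ\alpha^{-1}$, the preimage of
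  an idempotent $e$ is $S=\alpha(\eta^{-1}(e))$. For $s,f\in S$ with
  $f$ idempotent, Proposition~\ref{p:middle} gives $f^ksf^k=f^kff^k$,
  that is, $fsf=f$.
\end{proof}

\section{Decompositions of circuits, programs and words}\label{s:dec}

In this section and the next, $M$ is a finite monoid and inputs are
words over $A\cup\{\Box\}$. We let $\eta\colon A^*\to N$ be the product
of all morphisms from $A^*$ to $M$, to $M^\op$ and to $U_1$, with $N$
its image. Only the empty word is sent to $1$, and $N\in\V$ whenever
$M\in\V$. We let $m$ be the least common multiple of the exponents of
the subgroups of~$M$. If $\eta(g)=\eta(h)$, then
\begin{equation}\label{e:counts}
  \text{$g$ and $h$ contain the same letters, and }
  |g|_a\equiv|h|_a \pmod m\ \text{ for all } a\in A.
\end{equation}
For the first assertion, use the morphisms to~$U_1$. For the second,
send $a$ to an element of a subgroup of $M$ and all other letters to
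the identity of that subgroup.

\subsection{From circuits to systems of programs}

The first lemma is a qualitative form of the arguments on bounded-depth
graphs in~\cite{Pud94,RS03,KPT05}. Given a set $I$ of positions and a
set $H$ of gates, a path is \emph{free} if it starts in $I$ and none of
its nodes, except possibly the last, lies in~$H$.

\begin{lemma}\label{l:skeleton}
  Consider circuits of depth at most $d$ with $O(n)$ wires. After
  passing to a subsequence, there are a constant $K$, sets $H$ of
  $o(n)$ gates containing the output gate, and sets $I$ of at least
  $3n/4$ positions, partitioned into $K$ classes, such that:
  \begin{enumerate}
  \item at most $K$ free paths start at any position;
  \item a gate outside $H$ is reached by free paths from at most one
    position of each class.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Put $\delta=1/(8(d+2))$. We start with all positions in $I$ and only
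  the output gate in~$H$. We will shrink $I$ and enlarge $H$, which
  creates no free paths.

  Suppose there are $O(n)$ free paths of length $j$, as is the case for
  $j=0$. Apply Lemma~\ref{l:gap} to the measure that counts these paths
  according to the out-degree of their last node. Remove from $I$ the
  starting points of the at most $\delta n$ paths for which this degree
  lies in $(T,T_n]$. Only $o(n)$ nodes have out-degree above~$T_n$. Put
  them in $H$ if they are gates, and remove them from $I$ if they are
  positions. Now each free path of length $j$ has at most $T$ free
  extensions of length $j+1$. After $d$ such steps there are $O(n)$
  free paths in all.

  Apply Lemma~\ref{l:gap} once more, counting each free path according
  to the number of free paths with the same last node. Remove the
  starting points of the paths for which this number lies in $(T,T_n]$,
  and put in $H$ the $o(n)$ gates for which it exceeds~$T_n$. Each gate
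  outside $H$ is now reached by at most $T$ free paths. For a large
  constant $K_0$, at most $\delta n$ positions start more than $K_0$
  free paths, and we remove these too. In total, at most $n/8+o(n)$
  positions have been removed.

  Join two positions of $I$ when free paths lead from both to the same
  gate outside~$H$. This graph has degree at most $K_0T$, and a proper
  colouring with $K=K_0T+1$ colours gives the classes.
\end{proof}

\begin{remark}\label{r:programs}
  Fix the letters at all positions outside one class, and let
  $\tau\in M^H$. Under the hypothesis that the gates of $H$ have the
  values $\tau$, each wire entering $H$ carries a constant or a
  function of one position of the class. So each gate $c\in H$ gives a
  program $P_c^\tau$. By induction along the circuit, the gates of $H$
  have the values $\tau$ on an input if and only if each $P^\tau_c$ has
  value $\tau_c$ on it. These $o(n)$ programs have $O(n)$ instructions
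  in all, and together they read each position at most $K$ times. Which
  position an instruction reads is determined by the free paths, and
  does not depend on~$\tau$.
\end{remark}

\subsection{Programs that read each position few times}

The second lemma adapts the Ramsey argument of Barrington and
Straubing~\cite{BS95} to a family of programs.

\begin{lemma}\label{l:ramsey}
  For all $K$ and $s$ there is $R\geq s$ with the following property.
  Suppose a family of programs over $M$ on $R$ linearly ordered
  positions reads each position at most $K$ times in total. Then there
  is a set $S$ of $s$ positions such that each program
  \begin{enumerate}
  \item has a value that, on inputs blank outside $S$, depends only on
    the image under $\eta$ of the word spelled, or
  \item reads at most one position of~$S$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We pass a bounded number of times to a subset of the positions, which
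  can be kept as large as we wish by taking $R$ large. Discarded
  positions are made blank. Both alternatives are inherited by subsets.

  Apply the sunflower lemma to the sets of programs that read the
  various positions. The programs outside the kernel then
  satisfy~$(b)$. The kernel has at most $K$ programs, so it suffices to
  obtain $(a)$ for a single program.

  We claim that, on a large subset, the program is a concatenation of
  at most $2^K$ programs, each of which reads the positions in weakly
  increasing or weakly decreasing order. We use induction on~$K$. The
  claim is clear if many positions are not read. Otherwise, assign to
  each position that is read the interval from its first to its last
  instruction. If many of these intervals are pairwise disjoint, the
  Erd\H os--Szekeres theorem applies. If not, many of them contain a
  common instruction. Cut the program just after that instruction. All
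  but one of the corresponding positions are read in both parts, and
  hence at most $K-1$ times in each. Applying the induction hypothesis
  to one part and then to the other proves the claim.

  It remains to treat a program that reads in increasing order, the
  decreasing case being the same over~$M^\op$. Its value has the form
  $\prod_p b_p(x_p)$, where $x_p$ is the letter at $p$ and
  $b_p\colon A\cup\{\Box\}\to M$. Colour a pair $p<p'$ by $b_p$ and by
  $\prod_{p<q<p'}b_q(\Box)$. Take a large homogeneous set, with colour
  $(b,c)$, and discard its first and last elements. On an input that
  spells $a_1\cdots a_j$ on the remaining positions, the value is
  \[
    c_1\,\bigl(c\,b(a_1)\bigr)\cdots\bigl(c\,b(a_j)\bigr)\,c\,c_2
  \]
  for constants $c_1,c_2$. The morphism $a\mapsto c\,b(a)$ factors
  through $\eta$, which gives~$(a)$.
\end{proof}

\subsection{Idempotent pieces}

A \emph{piece} of a word over $M$ is a factor divided into
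\emph{blocks} that all have the same idempotent product. A letter is
\emph{$T$-interior} if it lies in a block that has a predecessor and a
successor in its piece, and all three blocks have length at most~$T$.

\begin{lemma}\label{l:pieces}
  Let $\delta>0$ and $\ell_n\to\infty$. For each $n$, consider a random
  list of $o(n)$ words over $M$ of total length $O(n)$, where these
  bounds hold for all outcomes. After passing to a subsequence, there
  are a constant $T$ and integers $t_n=o(n)$ for which the following
  holds with probability at least $1/2$. The words contain a family of
  at most $t_n$ disjoint pieces, each of length at most $\ell_n$, such
  that all but $\delta n$ letters are $T$-interior.
\end{lemma}
\begin{proof}
  Choose a tree as in Theorem~\ref{t:simon} for each non-empty word,
  and let the size of a node be its number of leaves. Let $\mu_n(j)$ be
  the expected number of pairs formed by a leaf and an ancestor of
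  size~$j$. Since heights are bounded, $\mu_n$ has mass $O(n)$. Apply
  Lemma~\ref{l:gap} with $\delta/8$, taking $T_n\leq\ell_n/2$. Call a
  node small, medium or large according as its size is at most $T$, in
  $(T,T_n]$, or above~$T_n$. There are $O(n/T_n)$ large nodes. With
  probability at least $1/2$, at most $\delta n/4$ leaves have a medium
  ancestor. Assume that this is so.

  For each large node whose children share an idempotent value, take
  the maximal runs of consecutive children that are not large, and use
  these children as blocks. The runs are disjoint, and there are
  $O(n/T_n)$ of them. Cutting them between blocks, we obtain
  $O(n/T_n+n/\ell_n)$ pieces of length at most~$\ell_n$.

  A leaf without medium ancestors lies under a maximal small node,
  which is a root or a child of a large node. Only $o(n)$ such nodes
  are roots, children of binary large nodes, or first or last blocks of
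  pieces. Under any other such node the leaves are $T$-interior, unless
  the node is next to a medium block. This last case involves at most
  twice as many leaves as the medium blocks contain. So at most
  $3\delta n/4+o(n)$ letters fail to be $T$-interior.
\end{proof}

\section{The replacement principle}\label{s:repl}

We now prove that circuits with linearly many wires overlook most
edits. We keep $M$, $\eta$ and $m$ from Section~\ref{s:dec}, and
$\sigma_r$ refers to this morphism~$\eta$.

\begin{proposition}\label{p:repl}
  Let $L\subseteq A^*$. Suppose that, for $n$ in an infinite set, the
  words of length $n$ in $L^\Box$ are recognized by $M$-circuits of
  bounded depth with $O(n)$ wires. Then $\sigma_r(n/2)=o(n)$ along that
  set, for every~$r$.
\end{proposition}

The proof occupies the rest of the section. Suppose the conclusion
fails. After passing to a subsequence, there are fixed non-empty words
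$g,h$ with $\eta(g)=\eta(h)$, and words $w$ of length at most $n/2$,
with $\Omega(n)$ disjoint occurrences of $g$ at which the edit $g\to h$
is critical. We will find two inputs that give the output gate the same
value, one spelling $w$ and the other spelling the result of exactly
one of these edits. This will be the desired contradiction.

Take $K$, $H$ and $I$ from Lemma~\ref{l:skeleton}. Put $s=3|g|+|h|$,
and take $R$ from Lemma~\ref{l:ramsey}.

\subsection{Cells and clusters}

Choose a constant $B\geq4KR$ so large that $w$ has at least
$\lfloor n/(2B)\rfloor$ of the critical occurrences. Replace that many
of them by \emph{windows} of $B$ consecutive positions, and append
blanks to reach length~$n$. At most $n/4$ positions lie outside $I$, so
at most $n/(3B)$ windows have fewer than $B/4$ positions in~$I$. Each
of the other windows has $R$ positions in one class, and for
$\Omega(n)$ of them this class is the same. In each of these windows we
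select $R$ positions of that class, call them a \emph{cell}, and make
the rest of the window blank. In each of the remaining windows we write
$g$ followed by blanks.

A \emph{placement} of $g$ in a cell is a filling of the cell that
spells~$g$. There are at most $2^R$ of them. A \emph{configuration} is
a choice of a placement of $g$ in each cell, so every configuration
spells~$w$. To \emph{freeze} a cell is to fix a placement in it and to
stop counting it as a cell.

Write the programs of Remark~\ref{r:programs} one after another on a
line. For each cell, consider the distances between consecutive
instructions that read it. By Lemma~\ref{l:gap}, after freezing at most
half of the cells, all these distances are either at most a constant
$T_0$ or greater than some $T_n\to\infty$. Split the instructions
reading a cell into groups at the long gaps. The interval spanned by a
group is a \emph{cluster} of the cell. A cell has at most $KR$
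clusters, each of length at most $KRT_0$.

Each cluster meets boundedly many others, and only $o(n)$ clusters
cross the boundary between two programs. By freezing further cells, we
may thus assume that the clusters are pairwise disjoint, that each lies
inside one program, and that $k=\Omega(n)$ cells remain. Each cluster
is now a program that depends only on its own cell. Nothing so far
depends on~$\tau$.

\subsection{A typical configuration}

Give the configurations the uniform distribution. Some $\tau\in M^H$ is
the vector of values of $H$ on a set $\cZ_0$ of probability at least
$|M|^{-|H|}=2^{-o(n)}$. We fix this $\tau$, and with it the programs.

Apply Lemma~\ref{l:ramsey} to the clusters of each cell. Label the $s$
positions obtained, in order, with the letters of the word
\[
  g\cdot gh\cdot g.
\]
The positions labelled by the central factor $gh$ are the \emph{middle}
ones. A filling of the cell is \emph{admissible} if each labelled
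position is blank or carries its label, and all other positions are
blank. Let $g^\circ$ and $h^\circ$ be the admissible fillings that
occupy exactly the middle $g$ and exactly the middle $h$. An admissible
filling \emph{switches} the positions where it differs from~$g^\circ$.
A position is \emph{mobile} if some admissible placement of $g$
switches it.

For each letter $a$ of $g$, fix a factorization $g=g'ag''$. For a
middle position $p$ labelled $a$, let $f_p$ be the placement that
occupies the prefix $g'$ of the left copy of $g$, the position $p$, and
the suffix $g''$ of the right copy. Since $g$ and $h$ have the same
letters, these placements show that all middle positions are mobile.

Call a cluster \emph{active} if it fails alternative $(a)$ of
Lemma~\ref{l:ramsey} and reads a mobile position. By alternative~$(b)$,
this is the only labelled position that it reads. When $g^\circ$ is
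replaced by $h^\circ$ or by an admissible placement of $g$, only active
clusters can change value, and they can do so only if their position is
switched.

Given a configuration, turn each program into a word over $M$ by
writing one letter for the value of each cluster and one for each
instruction outside the clusters. Two clusters of the same cell then
lie in different words, or at a distance that tends to infinity
uniformly. Apply Lemma~\ref{l:pieces} to a uniformly random element
of~$\cZ_0$. Take $\ell_n$ smaller than that distance, so that
\begin{equation}\label{e:one}
  \text{a piece contains at most one cluster of each cell,}
\end{equation}
and take $\delta$ with $\delta n\leq2^{-R-2}k$. Let $T$ be the constant
obtained. There are only $2^{o(n)}$ possibilities for the endpoints and
the products of $o(n)$ pieces. Hence these data are the same for all
members of some set $\cZ\subseteq\cZ_0$ of probability $2^{-o(n)}$.

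In a uniformly random configuration, each cell holds $g^\circ$ with
probability at least $2^{-R}$, independently of the others. By the
Chernoff bound, fewer than $2^{-R-1}k$ cells do so only with
probability $2^{-\Omega(n)}$. So we can fix $z\in\cZ$ in which at least
$2^{-R-1}k$ cells hold~$g^\circ$. From now on, blocks are those chosen
for~$z$. A cell is \emph{good} if it holds $g^\circ$ in $z$ and all its
clusters are $T$-interior. There are at least $2^{-R-2}k$ good cells.

Let $C$ be an active cluster of a good cell, and let $e$ be the
idempotent of its piece. Let $y$ be the product of its block after the
position of $C$ is switched, and put $x_C=eye$.

\begin{lemma}\label{l:group}
  For all but $o(n)$ of these clusters, $x_C$ belongs to the maximal
  subgroup of $M$ with identity~$e$.
\end{lemma}
\begin{proof}
  Suppose $x_C$ is not in that subgroup. Since $x_C\in eMe$ and $M$ is
  finite, we have $e\notin Mx_CM$. Fix an admissible placement of $g$
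  that switches the position of~$C$. Consider the event that the cell
  of $C$ holds this placement, while all other cells with a cluster in
  the block of $C$ or in its two neighbours agree with~$z$.
  By~\eqref{e:one}, these three blocks then have products $e$, $y$,
  $e$. So the piece does not have product $e$, and the event is
  disjoint from~$\cZ$.

  This event involves at most $3T$ cells and has probability at least
  $2^{-3TR}$. Each cell is involved in boundedly many such events. If
  there are $t$ clusters of this kind, we can therefore choose
  $\Omega(t)$ of the events on disjoint sets of cells. They are
  independent, so $\cZ$ has probability at most $2^{-\Omega(t)}$. It
  follows that $t=o(n)$.
\end{proof}

\subsection{Reduction to an abelian group}

We thin out the good cells three times. First, we discard the $o(n)$
cells that have a cluster excluded by Lemma~\ref{l:group}. Second, we
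keep $\Omega(n)$ cells such that no two of their clusters lie in the
same block or in adjacent blocks of a piece. This is possible
by~\eqref{e:one}, because each cell conflicts with boundedly many
others. Third, we assign to each piece $P$ an independent uniformly
random element $x_P\in M$. We keep a cell if each of its active
clusters $C$ satisfies $x_C=x_P$, where $P$ is the piece
containing~$C$. By~\eqref{e:one}, a cell is kept with probability at
least $|M|^{-KR}$, so some assignment keeps $\Omega(n)$ cells. Call
them \emph{live}, and freeze all other cells as they are in~$z$.

Let $t=o(n)$ be the number of pieces, and put $G=\Z_m^t$. For a live
cell $i$ and an admissible filling $f$, define $v_i(f)\in G$ as
follows. Its coordinate at a piece is the number of active clusters of
$i$ in that piece whose position is switched by~$f$. In particular
$v_i(g^\circ)=0$.

\begin{lemma}\label{l:sum}
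  Fill each live cell $i$ with $f_i$, which is either $h^\circ$ or an
  admissible placement of~$g$. If $\sum_iv_i(f_i)=0$, then the gates of
  $H$ have the values $\tau$ on the resulting input.
\end{lemma}
\begin{proof}
  Compared with $z$, only the active clusters with a switched position
  change. Suppose a piece $P$ with idempotent $e$ contains $j>0$ of
  them. They lie in distinct blocks, and each of these blocks is
  preceded and followed by an unchanged block. So the product of $P$
  becomes $x_P^{\,j}$. Now $x_P$ lies in a group with identity $e$, and
  $m$ divides $j$, so this product is still~$e$. Thus every program
  keeps its value, and Remark~\ref{r:programs} applies.
\end{proof}

\begin{lemma}\label{l:span}
  There are admissible placements $f^1,\dots,f^\rho$ of $g$, where
  $\rho\geq1$ is a constant, such that
  $v_i(h^\circ)=\sum_{j=1}^\rho v_i(f^j)$ for every live cell~$i$.
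\end{lemma}
\begin{proof}
  Identify the labelled positions of each cell with $1,\dots,s$, and
  let $[f]\in\Z_m^s$ be the indicator vector of the positions occupied
  by~$f$. The indicator vector of the switched positions is obtained
  from $[f]-[g^\circ]$ by changing the signs of a fixed set of
  coordinates. So $v_i(f)$ is a linear function of $[f]-[g^\circ]$.

  Let $W$ be the subgroup generated by the vectors $[f]-[g^\circ]$,
  where $f$ ranges over the admissible placements of~$g$. If $p$ and
  $p'$ are middle positions with the same label, then $W$ contains
  $[f_p]-[f_{p'}]$, which is the difference of the unit vectors at $p$
  and~$p'$. The vector $[h^\circ]-[g^\circ]$ is supported on the middle
  positions. By~\eqref{e:counts}, its coordinates with any given label
  add up to zero. So it lies in~$W$. As $W$ is finite, it is a sum of
  generators, with repetitions allowed.
\end{proof}

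\subsection{Cancelling one edit}

Assign each live cell, independently and uniformly at random, to one of
$\rho$ sets $X_1,\dots,X_\rho$. Say that a live cell $i$ is
\emph{$j$-cancellable} if there is $S_j\subseteq X_j\setminus\{i\}$
with
\[
  v_i(f^j)+\sum_{i'\in S_j}v_{i'}(f^j)=0.
\]
Consider the members $i$ of $X_j$ that are not $j$-cancellable. Their
vectors $v_i(f^j)$ have no non-empty subsequence of sum zero. By
Theorem~\ref{t:zero}, there are at most $D=m(1+t\ln m)=o(n)$ of them.

Whether $i$ is $j$-cancellable depends only on the assignment of the
other cells. Hence
\[
  \sum_i\Pr[\,i\text{ is not $j$-cancellable}\,]
  =\rho\sum_i\Pr[\,i\in X_j\text{ and $i$ is not $j$-cancellable}\,]
  \leq\rho D.
\]
So the expected number of live cells that fail for some $j$ is at most
$\rho^2D=o(n)$. Since there are $\Omega(n)$ live cells, for some
assignment some cell $i$ is $j$-cancellable for every~$j$.

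The corresponding sets $S_1,\dots,S_\rho$ are disjoint and do not
contain~$i$. Put $h^\circ$ in the cell $i$, put $f^j$ in each cell of
$S_j$, and leave the other cells as in~$z$. By Lemmas~\ref{l:span}
and~\ref{l:sum}, the output gate has the same value on this input as
on~$z$. But $z$ spells $w$, and the new input spells the result of one
critical edit of~$w$. This contradiction proves
Proposition~\ref{p:repl}.\qed

\section{Circuits with linearly many wires}\label{s:main}

The lower bound is now in place. We supply the matching circuits,
assemble the main theorem, and translate it into logic.

\subsection{Circuits for deterministic products}

The construction is the usual search by blocks, as used for commutative
gates in~\cite{KPT05}.

\begin{lemma}\label{l:upper}
  If $L$ is recognized by a monoid of $\LI\malcev\V$, then
  $L^\Box\in\Lin(\V)$.
\end{lemma}
\begin{proof}
  A language recognized by a monoid of $\V$ needs only one gate, and
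  unions present no difficulty. By Theorem~\ref{t:upol} and symmetry,
  it suffices to treat a left deterministic product $KaK'$ of regular
  languages with $K^\Box,K'^\Box\in\Lin(\V)$.

  Let $\alpha$ be the syntactic morphism of $K^\Box$. Its value on a
  word is determined by membership in finitely many quotients of
  $K^\Box$, so it can be computed in bounded depth with linearly many
  wires. The same holds for products in the image of $\alpha$, since we
  can represent its elements by words of one fixed length.

  If $u\in K^\Box$, then $\alpha(ua)$ is strictly below $\alpha(u)$ in
  Green's $\mathcal R$-order, because otherwise $K$ would meet $KaA^*$.
  Fix an $\mathcal R$-class~$X$. The prefixes of the input whose image
  is $\mathcal R$-above $X$ or in $X$ form an initial segment. Let
  $p_X$ be the position following the longest of them, if there is one.
  The marked letter $a$ of a factorization can only occur at one of the
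  boundedly many positions~$p_X$.

  To locate $p_X$, cut the input into at most $b=\lceil\sqrt n\,\rceil$
  segments of length at most~$b$. Compute the image of each segment,
  and then all prefix products of these images. This takes
  $O(n+b^2)=O(n)$ wires and identifies the segment containing~$p_X$.
  Copy out that segment and the image of the prefix before it, using
  $O(n)$ wires. With $O(b^2)$ more wires, compute the images of all
  prefixes that end in the segment. From one signal for its segment and
  one for its offset, each position now learns whether it lies before,
  at, or after $p_X$, at a cost of $O(1)$ wires. Finally, check that
  the letter at $p_X$ is $a$, and run the circuits for $K^\Box$ and
  $K'^\Box$ on the parts before and after $p_X$, with the other
  positions made blank.
\end{proof}

\subsection{The characterization}

\begin{theorem}\label{t:main}
  Let $\V$ be a pseudovariety of finite monoids that contains $U_1$ and
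  is closed under reversal. For an arbitrary language $L\subseteq A^*$,
  the following are equivalent:
  \begin{enumerate}
  \item $L^\Box$ is recognized by circuits of bounded depth with $O(n)$
    wires and gates from a monoid of~$\V$;
  \item $L$ is regular and its syntactic monoid belongs to
    $\LI\malcev\V$.
  \end{enumerate}
  In particular, a language with a neutral letter belongs to $\Lin(\V)$
  if and only if it satisfies~$(b)$.
\end{theorem}
\begin{proof}
  Assume $(a)$, with gates from $M\in\V$, and let $\eta\colon A^*\to N$
  be the morphism of Section~\ref{s:dec}. Then $N\in\V$, and $L$ is
  $\eta$-insensitive by Proposition~\ref{p:repl}. So $(b)$ follows from
  Theorem~\ref{t:sens}. The converse is Lemma~\ref{l:upper}.
\end{proof}

For regular languages and pseudovarieties defined by their groups, the
neutral letter is not needed.

\begin{corollary}\label{c:stable}
  Let $\bf H$ be a pseudovariety of finite groups. A regular language
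  belongs to $\Lin(\overline{\bf H})$ if and only if every subgroup of
  its stable monoid belongs to~$\bf H$.
\end{corollary}
\begin{proof}
  The pseudovariety $\overline{\bf H}$ contains $U_1$ and is closed
  under reversal. Let $L$ have syntactic morphism $\alpha$ and stable
  monoid $S=\alpha(A^s)\cup\{1\}$. If $S\in\overline{\bf H}$, cut the
  input into factors of length $s$, multiply their images with one
  gate, and combine the result with the fewer than $s$ remaining
  letters.

  Conversely, let $L\in\Lin(\overline{\bf H})$ and let $G$ be a
  non-trivial subgroup of~$S$. Its elements are images of words of
  length~$s$. As $\alpha$ is computed from finitely many quotients of
  $L$, substituting these words shows that the word problem of $G$ lies
  in $\Lin(\overline{\bf H})$. This language has a neutral letter and
  syntactic monoid~$G$. By Theorem~\ref{t:main},
  $G\in\LI\malcev\overline{\bf H}=\overline{\bf H}$.
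\end{proof}

\subsection{Applications to logic on words}

A \emph{$\V$-quantifier} is given by a monoid $M\in\V$, a map
$\{0,1\}^k\to M$ and a subset of~$M$. It evaluates $k$ formulas at each
position, multiplies the resulting elements from left to right, and
tests whether the product lies in the subset. A \emph{sparse guard} is
an arbitrary binary numerical predicate $G(x,y)$, possibly depending on
the length $n$, that holds for $O(n)$ pairs.

\emph{Sparse formulas} have one free variable. They are built from
letter predicates and arbitrary unary numerical predicates by Boolean
connectives and by guarded quantification. The latter forms a formula
in $x$ by applying a $\V$-quantifier to sparse formulas in $y$, where
$y$ ranges over the positions satisfying a sparse guard $G(x,y)$. A
\emph{sparse sentence} is a Boolean combination of unguarded
$\V$-quantifiers applied to sparse formulas.

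\begin{corollary}\label{c:logic}
  If a language with a neutral letter is defined by a sparse sentence,
  then its syntactic monoid is finite and belongs to $\LI\malcev\V$. If
  $\LI\malcev\V=\V$, the language is defined by a single
  $\V$-quantifier applied to letter predicates.
\end{corollary}
\begin{proof}
  Evaluating a subformula at all positions, given the values of its
  immediate subformulas, takes bounded depth and $O(n)$ wires. So
  Theorem~\ref{t:main} applies. For the last assertion, use the
  quantifier given by the syntactic monoid.
\end{proof}

The theorem also has a reading in the setting of~\cite{BG21}. The
languages $L\subseteq A^*$ with $L^\Box\in\Lin(\V)$ form a Boolean
algebra closed under quotients, so its dual is a Boolean space with an
internal monoid. Theorem~\ref{t:main} identifies this dual as the free
pro-$(\LI\malcev\V)$ monoid on~$A$.

\section{Examples}\label{s:ex}

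We close by spelling out what the results say about the three families
of quantifiers studied in~\cite{BG21}.

\subsection{Existential quantifiers}

If $\V$ is generated by $U_1$, then $\Lin(\V)$ is ${\rm AC}^0$ with
linearly many wires, and $\LI\malcev\V$ is the pseudovariety $\bf DA$.
Its languages are those of two-variable first-order logic with
order~\cite{TW98}. So these are the only languages with a neutral
letter in the class. This was proved in~\cite{KPT05} under the
assumption that the language is regular. If all aperiodic gates are
allowed, the languages with a neutral letter that we obtain are exactly
the star-free ones.

The bound $O(n)$ in Theorem~\ref{t:main} cannot be relaxed to
$O(n\log^*n)$, since every star-free language has ${\rm AC}^0$ circuits
with that many wires~\cite{CFL85}.

\subsection{Modular quantifiers}

Let $q\geq2$. Taking $\V$ to be generated by $U_1$ and $\Z_q$, we get
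all languages with a neutral letter in ${\rm ACC}^0[q]$ with linearly
many wires. They are regular, and the groups in their syntactic monoids
are abelian of exponent dividing~$q$. For instance, counting modulo
$q'$ is possible with linearly many wires only if $q'$ divides~$q$.

Now let ${\bf H}_q$ be the class of finite solvable groups whose order
divides a power of~$q$. With polynomially many wires, gates from
$\overline{\bf H}_q$ again give ${\rm ACC}^0[q]$~\cite{BT88}.
Straubing's conjecture says that the regular languages so obtained are
those whose stable monoid lies in~$\overline{\bf H}_q$.
Corollary~\ref{c:stable} proves this description for linearly many
wires.

\begin{corollary}\label{c:solv}
  For every $q$, the regular languages in $\Lin(\overline{\bf H}_q)$
  are exactly those whose stable monoid lies in $\overline{\bf H}_q$.
  In particular, the word problem of a finite non-solvable group has no
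  bounded-depth circuits with $O(n)$ wires over any finite solvable
  monoid.
\end{corollary}

More generally, distinct pseudovarieties of groups $\bf H$ give
distinct classes $\Lin(\overline{\bf H})$.

\subsection{Majority quantifiers}

By Barrington's theorem~\cite{Bar89}, a single gate over a non-solvable
group computes majority with polynomially many wires. Linearly many
wires never suffice, whatever the monoid and the depth.

\begin{corollary}\label{c:maj}
  Fix a finite monoid $M$ and a depth~$d$. The $M$-circuits of depth at
  most $d$ that compute the majority of $n$ bits have $\omega(n)$
  wires. In particular, this holds for ${\rm ACC}^0$ circuits of any
  fixed depth and modulus.
\end{corollary}
\begin{proof}
  Suppose that $O(n)$ wires suffice for infinitely many~$n$. Let $L$
  consist of the words over $\{a,b\}$ with more $a$'s than $b$'s.
  Encode $a$, $b$ and $\Box$ by $11$, $00$ and $01$, and set the last
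  bit to $0$ if $n$ is odd. This gives circuits with linearly many
  wires for $L^\Box$ at infinitely many lengths. Choose $j\geq1$ such
  that $\eta(a^j)$ is idempotent. For every $k$, the word
  $(a^j)^kb^{jk}$ has $k$ disjoint critical edits $a^j\to a^{2j}$. So
  $\sigma_{2j}(n)=\Omega(n)$, contrary to Proposition~\ref{p:repl}.
\end{proof}

By the self-reductions of Allender and Kouck\'y~\cite{AK10}, a lower
bound of $n^{1+\varepsilon}$ wires for majority in ${\rm ACC}^0$, with
$\varepsilon>0$ independent of the depth, would separate ${\rm ACC}^0$
from ${\rm TC}^0$. Our method does not reach that range, because
Lemma~\ref{l:skeleton} depends on the number of wires being linear.

\end{document}
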